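\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{hyperref}

\renewcommand{\paragraph}[1]{\medskip\par\noindent{\bf #1} }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mbox{\sc opt}}
\newcommand{\tran}{^{\mathsf T}}
\newcommand{\tO}{\widetilde O}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Tight Bounds on Parallel Time for\\ Pure and Mixed Packing/Covering Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the parallel time needed to $(1+\eps)$-approximate a packing/covering linear program depends on $\eps$. For pure packing and covering with a bounded number of non-zeros per row and column, we give a deterministic algorithm with time $\tO(1/\sqrt\eps)$ and polynomial work, improving on $\tO(1/\eps)$. We show that the exponent $1/2$ is optimal for these programs. We also show that the known exponent $1$ is optimal for general set-cover programs, and for mixed packing/covering with three non-zeros per row and column. The lower bounds apply to all algorithms doing quasi-polynomial work. They assume that, for some $\delta>0$, some problem in P has no circuits of quasi-polynomial size and depth $O(n^\delta)$.
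\end{abstract}

\section{Introduction}

Packing and covering linear programs (LPs) can be approximated quickly in parallel. Luby and Nisan~\cite{LN} showed that time $\tO(1/\eps^4)$ suffices. Young extended this to mixed packing/covering~\cite{Y01}, then obtained nearly linear work for that problem and for facility location~\cite{Y14}. The main question since has been the exponent of $1/\eps$. For pure packing/covering it fell to 3~\cite{AO}, to 2~\cite{MRWZ}, and recently to 1~\cite{DK}.

The exponent 1 is optimal for deterministic algorithms that see the matrix only through matrix-vector products~\cite{DK}. But a parallel algorithm can do much more than multiply by its input. For example, it can invert a matrix in polylog time. So the true exponent has remained open.

\paragraph{Results.}
Call an LP \emph{$\Delta$-sparse} if each row and column has at most $\Delta$ non-zeros. Thm.~\ref{thm:sparse} approximates $\Delta$-sparse pure packing/covering LPs in time $\tO(\Delta^{3/2}/\sqrt\eps)$, whatever the sizes of the coefficients, and $\Delta$-sparse facility location in time $\tO(\Delta/\sqrt\eps)$. Both bounds come from Thm.~\ref{thm:lp}, which applies to LPs with coefficients of any sign. The work is polynomial, not nearly linear.

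Thm.~\ref{thm:lower} gives lower bounds for arbitrary algorithms, under the following hypothesis.
\begin{quote}
{\bf (H)} For some $\delta>0$, some language in P has no Boolean circuits of depth $O(n^\delta)$ and size $2^{\polylog n}$.
\end{quote}
Under (H), none of these exponents can be lowered by any constant:
\begin{center}
\begin{tabular}{lccc}
class of LPs & parallel time & upper bound & lower bound\\ \hline
pure, general & $\eps^{-1}$ & \cite{DK} & Thm.~\ref{thm:lower} (i)\\
pure, $\Delta$-sparse, fixed $\Delta\ge3$ & $\eps^{-1/2}$ & Thm.~\ref{thm:sparse} & Thm.~\ref{thm:lower} (ii)\\
mixed, $\Delta$-sparse, fixed $\Delta\ge3$ & $\eps^{-1}$ & \cite{BSW} & Thm.~\ref{thm:lower} (iii)
\end{tabular}
\end{center}
In particular, on sparse inputs mixed packing/covering is quadratically harder than pure packing/covering. The first lower bound holds for set-cover LPs, so it applies to facility location too.

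Some hypothesis is to be expected, since an unconditional bound would separate P from NC. Hypothesis (H) is coarse: it names no problem and no exponent. It holds, for example, if quasi-polynomial-size circuits cannot substantially speed up repeated squaring, as is assumed for time-lock puzzles~\cite{RSW}.

\paragraph{Definitions.}
After scaling rows and columns, a \emph{pure covering LP} and its dual \emph{packing LP} are
\[
\min\{\one\cdot x : Ax\ge\one,\ x\ge0\}\quad\text{and}\quad\max\{\one\cdot y: A\tran y\le\one,\ y\ge0\},
\]
where $A$ is non-negative and has no zero row or column. In a \emph{set-cover LP}, $A$ is a 0/1 matrix. A \emph{$(1+\eps)$-approximate solution} is feasible and within a factor $1+\eps$ of the optimum, $\opt$. A \emph{mixed packing/covering LP} asks for $x\ge0$ with $Cx\ge\one$ and $Px\le\one$, where $C,P\ge0$. If it is feasible, the algorithm must find $x\ge 0$ with $Cx\ge\one$ and $Px\le(1+\eps)\one$. Facility location is defined in the appendix.

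\emph{Time} and \emph{work} mean the depth and size of a Boolean circuit of fan-in two. (Using a PRAM changes time only by polylog factors.) The input length is $N$, we take $\eps\le1/2$, and $\tO$ hides powers of $\log(N/\eps)$. We write $a^+=\max(a,0)$ and $a^-=\max(-a,0)$.

\paragraph{Techniques.}
The algorithm keeps an estimate $\sigma_e$ of the slack of each constraint $e$. In each of $O(\log(1/\eps))$ phases it minimizes a smooth penalty function by accelerated gradient descent. The preconditioner gives constraint $e$ weight $1/\sigma_e$, where an interior-point method would use $1/\sigma_e^2$. The penalty then has condition number $O(1/\eps)$. The iterates need not stay feasible or near the central path; a potential function charges their errors to the objective. Accelerated descent with a Laplacian preconditioner was used for undirected flow in~\cite{LRS}. The rescaled penalties resemble modified barriers~\cite{Polyak}, and paying for departures from the central path is an idea we take from~\cite{Madry}.

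The lower bounds encode circuits as LPs. The textbook encoding doubles the error at each gate. We instead encode the interactive proof of Goldwasser, Kalai and Rothblum~\cite{GKR}, built on sum-check~\cite{LFKN}, in which errors only add. The link between space-bounded interactive proofs and LPs is due to Condon~\cite{Condon}.

The exponent $1/2$ needs a further idea. A sparse LP pays for every value the prover might claim. So for a circuit of depth $D$ we need error about $1/D$ per layer with only about $D$ possible claimed values at a time. The protocol of~\cite{GKR} holds several elements of a field of size $D$, which is too many. We use a small field and a queue of claims that keep renewing one another.

Finally, a faster LP algorithm would make every circuit polynomially shallower, and this can be applied repeatedly. That is how a coarse hypothesis gives sharp exponents. (Circuit evaluation is used for a related kind of amplification in~\cite{LW}.)

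\paragraph{Other related work.}
Solving packing/covering LPs exactly is P-complete~\cite{TX}. The hardness result closest to ours in method is by Kalai, Raz and Regev~\cite{KRR}. They use no-signaling proofs to build LPs of quasi-polynomial size that are hard to approximate in small space. For the dependence on $\eps$, \cite{KY} gives lower bounds for Dantzig-Wolfe-type algorithms. As summarized in~\cite{DK}, \cite{KWZ} rules out work $\tO(N/\eps^{0.165})$ if sparse linear systems are hard. Interior-point methods~\cite{Renegar,LS} depend only logarithmically on $1/\eps$, but their iteration counts are polynomial in the dimension.

\paragraph{Future work.}
We do not determine the best dependence on $\Delta$, nor the exponent for mixed LPs that are not sparse. Our reductions have quasi-polynomial size. Can the same exponents be derived from $\mathrm P\ne\mathrm{NC}$ alone?

\section{Sparse Packing and Covering}

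\begin{theorem}\label{thm:sparse}
There are deterministic $(1+\eps)$-approximation algorithms, doing polynomial work,

\noindent (i) for $\Delta$-sparse pure packing and covering LPs, in time $\tO(\Delta^{3/2}/\sqrt\eps)$, and

\noindent (ii) for $\Delta$-sparse facility-location LPs, in time $\tO(\Delta/\sqrt\eps)$.
\end{theorem}

We start with a result for general LPs. Consider $\min\{b\cdot z: Bz\ge c\}$, where $B$ has full column rank and rows $B_e$. Write $s(z)=Bz-c$ for the slacks. Given positive weights $\omega_e$ with sum $\Omega$, call the LP \emph{bounded} if
\begin{itemize}\setlength{\itemsep}{0pt}
\item $|c_e|\le1$ for all $e$,
\item some optimal solution $z^*$ has slacks $s^*=s(z^*)\le\one$, and
\item some optimal dual solution $u^*$ (so $u^*\ge0$ and $B\tran u^*=b$) has $u^*\le\omega$.
\end{itemize}

\begin{theorem}\label{thm:lp}
Given a bounded LP, Alg.~\ref{alg} returns $z$ such that
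\begin{equation}\label{eq:goal}
b\cdot z+\sum_e\omega_e\,s_e(z)^-\ \le\ \opt+\eps\,\Omega .
\end{equation}
It inverts $O(\log(1/\eps))$ matrices and takes $O(\eps^{-1/2}\log(1/\eps))$ gradient steps. It runs in time $\tO(1/\sqrt\eps)$ with polynomial work.
\end{theorem}

\begin{algorithm}[t]
\caption{Parallel algorithm for bounded LPs}\label{alg}
\begin{algorithmic}[1]
\Function{Bounded-LP}{$B,b,c,\omega,\eps$}
\State Initialize $z\gets0$, $\mu\gets1$, and $\sigma_e\gets1$ for all $e$.
\While{$\mu>\eps/24$} \Comment{one \emph{phase}; here $\mu\le\sigma_e\le1$}
\State Define $h_e(s)=\dfrac{6\mu}{\sigma_e+s^+}+\dfrac{s^-}{\sigma_e}-\dfrac{\mu s}{\sigma_e}$ \ and \ $Q=B\tran\operatorname{diag}(\omega_e/\sigma_e)\,B$.
\State Define $f(z')=b\cdot z'-\sum_e\omega_e\int_0^{s_e(z')}h_e(s)\,ds$.
\State Find $\hat z$ with $\|\nabla f(\hat z)\|^2_{Q^{-1}}\le\mu^3\,\Omega$. \Comment{by Lemma~\ref{lem:agd}}\label{line:solve}
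\State Let $z\gets(z+\hat z)/2$ and $\mu\gets3\mu/4$.
\State For each $e$, let $\sigma_e$ be the point of $[\mu,1]$ nearest to $(\sigma_e+s_e(\hat z)^+)/4$.
\EndWhile
\State \Return $z$
\EndFunction
\end{algorithmic}
\end{algorithm}

\subsection{Proof of Thm.~\ref{thm:lp}}

Define the potential
\[
\Phi\ =\ b\cdot z-\opt+\sum_e\omega_e\Big[(\sigma_e-s_e(z))^++\frac{\mu\,s^*_e}{\sigma_e}\Big].
\]

\begin{lemma}\label{lem:pot}
Initially and after each phase, $\Phi\le24\,\mu\,\Omega$.
\end{lemma}
\begin{proof}
We have $\opt=c\cdot u^*\ge-\Omega$, so initially $\Phi\le4\Omega$. Consider a phase, and mark values at its end with primes. Fix $e$ and omit it from the notation. Write $s=s_e(\hat z)$, $h=h_e(s)$ and $\kappa=(\sigma+s^+)/4$. Then $\min(1,\kappa)\le\sigma'\le\kappa+\mu$.

For the first term in the bracket,
\[
2(\sigma'-s(z'))\ \le\ 2\mu+\frac{\sigma+s^+}2-s-s(z)\ \le\ 2\mu+(\sigma-s(z))+\Big(s^--\frac\sigma2\Big).
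\]
Since $s^--\sigma/2\le(s^-)^2/(2\sigma)$, this gives
\begin{equation}\label{eq:one}
2(\sigma'-s(z'))^+\ \le\ 2\mu+(\sigma-s(z))^++\frac{(s^-)^2}{2\sigma}.
\end{equation}
For the second term, $1/\sigma'\le1+1/\kappa$ and $2\mu'/\kappa=6\mu/(\sigma+s^+)\le h+\mu s^+/\sigma$. Also $s^+s^*\le s^*+s^2/4$, because $0\le s^*\le1$. Hence
\begin{equation}\label{eq:two}
\frac{2\mu's^*}{\sigma'}\ \le\ 2\mu+h s^*+\frac{\mu s^*}\sigma+\frac{\mu s^2}{4\sigma}.
\end{equation}
For the objective, let $g=\nabla f(\hat z)=b-\sum_e\omega_eh_eB_e\tran$. Then
\begin{equation}\label{eq:three}
2(b\cdot z'-\opt)\ =\ (b\cdot z-\opt)+g\cdot(\hat z-z^*)+\sum_e\omega_eh_e\,(s_e-s^*_e).
\end{equation}
Add the $\omega$-weighted sums of~\eqref{eq:one} and~\eqref{eq:two} to~\eqref{eq:three}. The terms $hs^*$ cancel. By the definition of $h$,
\[
hs\ \le\ 6\mu-(s^-)^2/\sigma-\mu s^2/\sigma .
\]
So, writing $\|v\|^2=\sum_e\omega_ev_e^2/\sigma_e$,
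\[
2\Phi'\ \le\ \Phi+10\mu\Omega+g\cdot(\hat z-z^*)-\tfrac34\mu\|s\|^2 .
\]
Now $\|\hat z-z^*\|_Q\le\|s\|+\|s^*\|$ and $\|s^*\|^2\le\Omega/\mu$. By line~\ref{line:solve},
\[
g\cdot(\hat z-z^*)\ \le\ \sqrt{\mu^3\Omega}\,\|s\|+\mu\Omega\ \le\ \tfrac34\mu\|s\|^2+2\mu\Omega .
\]
Thus $2\Phi'\le\Phi+12\mu\Omega\le36\mu\Omega$, that is, $\Phi'\le24\mu'\Omega$.
\end{proof}

The left side of~\eqref{eq:goal} is at most $\opt+\Phi$, so Lemma~\ref{lem:pot} proves~\eqref{eq:goal}.

\begin{lemma}\label{lem:agd}
Line~\ref{line:solve} takes $O(\mu^{-1/2}\log(2/\mu))$ gradient steps. Each multiplies once by $B$, $B\tran$ and $Q^{-1}$.
\end{lemma}
\begin{proof}
Each $h_e$ is continuous. Since $\mu\le\sigma_e\le1$, we have $\mu/\sigma_e\le-h_e'(s)\le7/\sigma_e$ for $s\ne0$. So $f$ is $\mu$-strongly convex and $7$-smooth in the norm $\|\cdot\|_Q$. For such a function, $k$ steps of Nesterov's method multiply $f-\min f$ by at most $2(1-\sqrt{\mu/7})^k$~\cite[\S2.2]{Nesterov}. Also
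\[
2\mu\,(f-\min f)\ \le\ \|\nabla f\|_{Q^{-1}}^2\ \le\ 14\,(f-\min f).
\]
Start the method at $0$. There $\nabla f=B\tran v$, where $v_e=u^*_e-\omega_eh_e(-c_e)$, so $|v_e|\le9\omega_e/\mu$. Hence $\|\nabla f(0)\|^2_{Q^{-1}}\le\sum_e\sigma_ev_e^2/\omega_e\le81\,\Omega/\mu^2$. The error therefore has to fall only by a factor $O(1/\mu^{6})$.
\end{proof}

The values of $\mu$ decrease geometrically, so there are $O(\eps^{-1/2}\log(1/\eps))$ steps in all. Each step and each inversion~\cite{Csanky} takes polylog time and polynomial work. (The appendix discusses precision.) This proves Thm.~\ref{thm:lp}. \qed

\subsection{Proof of Thm.~\ref{thm:sparse} (i)}

Let $x^*$ and $y^*$ be optimal for the covering and packing LPs. Write $i\sim j$ if $A_{ij}>0$, and define
\[
\bar y_i=1/\max_jA_{ij},\qquad\bar x_j=\sum_{i\sim j}\bar y_i,\qquad t=A\bar x .
\]
Clearly $y^*\le\bar y$. By complementary slackness, $x^*_j=\sum_iy^*_iA_{ij}x^*_j$, and $A_{ij}x^*_j\le1$ whenever $y^*_i>0$. So $x^*\le\bar x$, and $\one\le Ax^*\le t$. Since $A\tran\bar y\le\Delta\one$, the vector $\bar y/\Delta$ is feasible. Hence $\one\cdot\bar y\le\Delta\opt$ and $\one\cdot\bar x\le\Delta^2\opt$. For both LPs the total weight will be
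\[
\Omega\ =\ \one\cdot\bar x+\bar y\cdot t\ \le\ (1+\Delta)\,\one\cdot\bar x\ \le\ 2\Delta^3\opt .
\]
We apply Thm.~\ref{thm:lp} with accuracy $\eps/(4\Delta^3)$, so the error in~\eqref{eq:goal} is at most $\eps\opt/2$. It remains to write each LP in bounded form and to repair the output.

\paragraph{Covering.}
Use the constraints $x_j/\bar x_j\ge0$, with weight $\bar x_j$, and $(A_ix-1)/t_i\ge0$, with weight $t_i\bar y_i$. Their optimal multipliers are $\bar x_j(1-(A\tran y^*)_j)$ and $t_iy^*_i$, so the LP is bounded. The left side of~\eqref{eq:goal} is $\one\cdot x^++\sum_i\bar y_i(1-A_ix)^+$. Replace $x$ by $x^+$. Then fill the deficit of each row $i$ using its largest entry, at cost $\bar y_i$ per unit. The result is feasible and costs at most $(1+\eps/2)\opt$.

\paragraph{Packing.}
Minimize $-\one\cdot y$ subject to $y_i/\bar y_i\ge0$, with weight $t_i\bar y_i$, and $1-(A\tran y)_j\ge0$, with weight $\bar x_j$. The optimal multipliers are $\bar y_i(A_ix^*-1)$ and $x^*_j$, so this LP is bounded too. We get $y$ with
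\[
\one\cdot y-t\cdot y^--\sum_j\bar x_j\big((A\tran y)_j-1\big)^+\ \ge\ (1-\eps/2)\opt .
\]
None of the following three steps decreases the left side. First replace $y$ by $y^+$. This raises the last sum by at most $\bar x\cdot A\tran y^-=t\cdot y^-$. Next lower each $y_i>\bar y_i$ to $\bar y_i$. Each unit removed lowers the overload of the column $j$ with $A_{ij}=1/\bar y_i$ by $1/\bar y_i$, and $\bar x_j\ge\bar y_i$. Finally divide each $y_i$ by $\max\{1,\max_{j\sim i}(A\tran y)_j\}$. This removes all overloads, and loses at most $\sum_j((A\tran y)_j-1)^+\sum_{i\sim j}\bar y_i$, which is the last sum. The result is feasible, with value at least $\opt/(1+\eps)$. \qed

\medskip
Part (ii) is similar and is proved in the appendix.

\section{Lower Bounds}

\begin{theorem}\label{thm:lower}
Fix $\gamma\in(0,1/2)$. Suppose that some $(1+\eps)$-approximation algorithm, possibly randomized, does work $2^{\polylog(N/\eps)}$ and handles

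\noindent (i) set-cover LPs, or their duals, in time $\tO(\eps^{-1+\gamma})$, or

\noindent (ii) $3$-sparse covering LPs, or their duals, in time $\tO(\eps^{-1/2+\gamma})$, or

\noindent (iii) $3$-sparse mixed packing/covering LPs in time $\tO(\eps^{-1+\gamma})$.

\noindent Then, for every $\delta>0$, every circuit of size $S$ has an equivalent circuit of depth $O(S^\delta)$ and size $2^{\polylog S}$. In particular, (H) is false.
\end{theorem}

Fix a circuit with one output, $S\ge2$ nodes and depth $D\ge1$, and let $\lambda=\lceil\log_2S\rceil$. We turn the circuit into a game, and the game into an LP for each of the three cases.

\subsection{The game}

The game has two parameters: a power of two $q\ge4$ and an integer $\ell\ge1$. Let $\F$ be the field with $q$ elements.

\paragraph{Polynomials.}
Index the nodes by $\{0,1\}^\lambda$, padding with dummy nodes, so that the output has index $0$. In layer $0$, input nodes hold the input bits and other nodes hold $0$. In layer $k\ge1$, each gate is applied to the values of its two predecessors in layer $k-1$, and every other node copies itself. Let $f_k:\F^\lambda\to\F$ be the multilinear extension of layer $k$. Then $f_D(0)$ is the output.

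Let $G(z,u,v,\alpha,\beta)$ be the multilinear extension of the following Boolean function. If node $z$ reads nodes $u$ and $v$, it is the value that $z$ computes from the bits $\alpha,\beta$. Otherwise it is $0$. For $k\ge1$ define
\[
g_{k,2\lambda}(z,u,v)=G\big(z,u,v,f_{k-1}(u),f_{k-1}(v)\big).
\]
This has degree at most two in each coordinate of $(u,v)$. Let $g_{k,i}$ be its sum over all Boolean values of the last $2\lambda-i$ coordinates. Then $g_{k,0}=f_k$, since both are multilinear and they agree on $\{0,1\}^\lambda$.

\paragraph{Steps.}
A \emph{claim} asserts that one of these polynomials has a given value at a given point. A verifier holds a few claims. In each \emph{step} a prover chooses a \emph{legal action}, and loses if there is none. The verifier then draws a uniform $t\in\F$ and replaces one or two claims by new ones. There are five kinds of step.
\begin{itemize}\setlength{\itemsep}{0pt}
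\item \emph{Sum}, on $g_{k,i}(w)=\alpha$ with $i<2\lambda$. The action is a polynomial $h$ of degree at most two with $h(0)+h(1)=\alpha$. The new claim is $g_{k,i+1}(w,t)=h(t)$.
\item \emph{Split}, on $g_{k,2\lambda}(z,u,v)=\alpha$. The action is a pair with $G(z,u,v,\beta_1,\beta_2)=\alpha$. The new claims are $f_{k-1}(u)=\beta_1$ and $f_{k-1}(v)=\beta_2$.
\item \emph{Align} coordinate $i$, on $f_k(u)=\alpha_1$ and $f_k(v)=\alpha_2$. The action is a pair of polynomials of degree at most one with $h_1(u_i)=\alpha_1$ and $h_2(v_i)=\alpha_2$. In the new claims both $u_i$ and $v_i$ become $t$, and the values are $h_1(t)$ and $h_2(t)$.
\item \emph{Join}, on two claims about the same polynomial at the same point. The one action is legal if the values agree. One claim is dropped.
\item \emph{Copy}, on any claim. The one action is legal, and the claim is duplicated.
\end{itemize}

\begin{lemma}\label{lem:step}
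If a step acts on true claims, some legal action makes the new claims true for every $t$. If it acts on a false claim, then every legal action leaves some new claim false, except for at most two values of $t$.
\end{lemma}
\begin{proof}
For the first part the prover sends the true restrictions or values. For the second, in a sum or align step, a legal polynomial for a false claim differs from the true restriction. So the two agree at no more than two points. In a split step, true values $\beta_1,\beta_2$ would make the old claim true. Join and copy are immediate.
\end{proof}

\paragraph{Schedule.}
The verifier keeps a queue of $\ell$ claims, all initially $f_D(0)=1$. For $k=D,\ldots,1$ it plays $\ell$ \emph{rounds}, during which each queued claim concerns $f_k$ or $f_{k-1}$.

A round brings $\ell$ claims into a work area, one at a time. The first is the oldest claim, which leaves the queue. The others are copies of the remaining $\ell-1$ claims. A claim about $f_k$ in the work area is turned into two claims about $f_{k-1}$, by $2\lambda$ sum steps and a split. Whenever the work area has two claims about $f_{k-1}$, they are merged by $\lambda$ align steps and a join. So it never holds more than three claims. At the end of the round it holds one claim about $f_{k-1}$, which enters the queue.

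A round has at most $8\ell\lambda$ steps, so the game has $R\le8\ell^2\lambda D$ steps. At the end all claims concern $f_0$. The prover wins if they are all true.

\paragraph{States.}
The verifier stores its random choices in an array $p\in\F^a$, where $a=3\lambda(\ell+2)+1$. Each coordinate of each claim's point is either $0$ or a reference to a cell of $p$. Each step writes its $t$ into the first cell to which no claim refers; call the new array $p^t$. The step number $r$ alone determines which cells and polynomials the claims refer to.

A \emph{position} is a pair $(r,p)$. There are $\Pi=q^a$ positions for each $r\in\{0,\ldots,R\}$. If $p$ and $t$ are uniform and independent, then $p^t$ is uniform. A \emph{label} $\tau$ lists the values of the current claims, and a \emph{state} is a triple $(r,p,\tau)$. For $r=0$ we allow only the label $(1,\ldots,1)$, and the game may start from any $p$. A label is \emph{true} if all its claims are true, and \emph{false} otherwise. Each position with $r\ge1$ has exactly one true label.

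\begin{lemma}\label{lem:game}
Each position has at most $q^{\ell+2}$ labels. Each state has at most $q^4$ legal actions and at most $q^7$ incoming transitions. Moreover:

\noindent (a) If the output is $1$, the prover can keep the label true, and so always win. From a uniform starting position, this \emph{honest} play visits each state with probability at most $1/\Pi$.

\noindent (b) If the output is $0$, then from any starting position the prover wins with probability at most $\ell D\,(16\ell\lambda/q)^\ell$.

\noindent (c) If $\ell=1$, a legal action from a false label leads to the true label for at most two values of $t$.
\end{lemma}
\begin{proof}
There are at most $\ell+2$ claims at a time, and an action is at most four field elements. A transition into a given state is determined by the old content of the overwritten cell, the old values of at most two claims, and the action. This gives the counts. Parts (a) and (c) follow from Lemma~\ref{lem:step}.

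For (b), call a round \emph{lucky} if it starts with a false claim in the queue, is completed, and adds a true claim to the queue. In such a round a false claim enters the work area, and at some later step the work area stops containing one. By Lemma~\ref{lem:step}, given any history, a round is lucky with probability at most $\eta=8\ell\lambda\cdot2/q$.

Suppose the prover wins, and let $j$ be the first round after which the whole queue is true. The $\ell$ initial claims are false, so $j\ge\ell$. The queue then consists of the claims added in rounds $j-\ell+1,\ldots,j$. By the choice of $j$, all these rounds were lucky. For each $j$ this has probability at most $\eta^\ell$, and there are $\ell D$ rounds.
\end{proof}

The states, actions and transitions do not depend on the circuit's input. The input determines only which labels are true.

\subsection{The LP for part (i)}

\begin{lemma}\label{lem:setcover}
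There is a set-cover LP of size $2^{\polylog S}$ whose optimum, given to within a factor $1+\eps$, determines the output, where $1/\eps=O(\lambda D)$.
\end{lemma}
\begin{proof}
Take $\ell=1$, and let $q$ be the least power of two with $q\ge32\lambda D$, so $q\ge4R$. A \emph{move} is a state together with either a legal action or the word ``stop''. A stop move leads nowhere, and it is the only move when $r=R$.

The LP has one variable for each move, and minimizes their sum. Let $x(r,p,\tau)$ be the sum of the variables at state $(r,p,\tau)$. Let $\operatorname{in}(r,p,t,\tau)$ be the sum of the variables at position $(r,p)$ whose action leads to label $\tau$ when $t$ is drawn. The constraints are
\begin{align}
\textstyle\sum_\tau x(r,p,\tau)&\ge1&&\text{for each position $(r,p)$},\label{eq:a}\\
\textstyle\operatorname{in}(r,p,t,\tau)+\sum_{\tau'\ne\tau}x(r+1,p^t,\tau')&\ge1&&\text{for $r<R$ and all $p,t,\tau$},\label{eq:b}\\
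x(R,p,\tau)&\ge1&&\text{for each $p$, with $\tau$ its true label}.\label{eq:c}
\end{align}
All coefficients are 0 or 1, and the stop moves make the LP feasible. If the output is $1$, put weight $1$ on the honest move at each position (the stop move at the true label, if $r=R$). This is feasible and costs $(R+1)\Pi$.

Suppose the output is $0$, and take any feasible solution. Let $1+e(r,p)$ be the left side of~\eqref{eq:a}, and let $w(r,p)$ be the part of it on false labels. Let $e_r\ge0$ and $w_r$ be the averages over $p$. Then $w_0\ge1$, and $w_R\le e_R$ by~\eqref{eq:c}. Apply~\eqref{eq:b} to the true label at $(r+1,p^t)$, and average over $t$. By Lemma~\ref{lem:game} (c),
\[
\big(1+e(r,p)-w(r,p)\big)+\tfrac2q\,w(r,p)+\mathbb E_t\,w(r+1,p^t)\ \ge\ 1 .
\]
Averaging over $p$ gives $(1-2/q)\,w_r\le w_{r+1}+e_r$. Hence $\sum_re_r\ge(1-2/q)^Rw_0\ge1/2$, and the cost is at least $(R+1+\frac12)\Pi$. Take $\eps=1/(3(R+1))$.
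\end{proof}

\subsection{The LPs for parts (ii) and (iii)}

\begin{lemma}\label{lem:sparse}
There are $3$-sparse LPs of size $2^{\polylog S}$ of the following two kinds.

\noindent (a) A covering LP whose optimum, given to within a factor $1+\eps$, determines the output, where $1/\eps\le D^{2+\gamma}\polylog S$.

\noindent (b) A mixed LP that is feasible if the output is $0$, and has no $(1+\eps)$-approximate solution if the output is $1$, where $1/\eps\le D\polylog S$.
\end{lemma}
\begin{proof}
Let $q$ be the least power of two with $q\ge(16\lambda^2)^{(1+\gamma)/\gamma}$, so $q=\polylog S$. Let $\ell$ be least with $q^{\ell}\ge(2\lambda D)^{1+\gamma}$. Since $D\le2^\lambda$ and $q^{1/(1+\gamma)}\ge16\lambda^2$, we have $\ell\le\lambda$. So $16\ell\lambda/q\le q^{-1/(1+\gamma)}$, and the bound in Lemma~\ref{lem:game} (b) is at most $1/2$. Also
\[
R\le D\polylog S,\qquad q^\ell\le q\,(2\lambda D)^{1+\gamma},\qquad \Pi\le2^{\polylog S}.
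\]

Turn the game into an acyclic graph with in-degrees and out-degrees at most two, as follows. Replace the prover's choice at each state by a binary tree of \emph{choice nodes}. Replace each draw of $t$ by a complete binary tree of \emph{chance nodes}, each moving to one of two successors with equal probability. Merge the transitions into each state by a binary tree of choice nodes with one successor each. Final states, and states with no legal action, are sinks.

Every path has at most $T=O(R\log q)$ nodes, and the graph has $Z=O(R\,\Pi\,q^{\ell+7})$ nodes. Each node belongs to a tree attached to one state, and is visited only if that state is. So, when the output is $1$, honest play from a uniform start visits each node with probability at most $1/\Pi$.

Give each node $s$ two non-negative variables $v_s$ and $\bar v_s$, and impose the covering constraints
\begin{align*}
v_s+\bar v_{s'}&\ge1&&\text{for each choice node $s$ and each successor $s'$},\\
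v_s+\tfrac12\bar v_{s'}+\tfrac12\bar v_{s''}&\ge1&&\text{for each chance node $s$, with successors $s',s''$},\\
v_s&\ge1&&\text{for each final state $s$ with a true label},\\
2\bar v_s&\ge1&&\text{for each starting state $s$}.
\end{align*}
Write $e_s=v_s+\bar v_s-1$. For the LP in (a), add the constraints $v_s+\bar v_s\ge1$ and minimize $\sum_s(v_s+\bar v_s)=Z+\sum_se_s$. For the LP in (b), add the packing constraints $v_s+\bar v_s\le1$ instead. Both LPs are $3$-sparse.

Suppose the output is $0$. Let $v_s$ be the prover's best winning probability from $s$, and let $\bar v_s=1-v_s$. This satisfies all the constraints, with every $e_s=0$. So the LP in (a) has optimum $Z$, and the LP in (b) is feasible.

Suppose the output is $1$, and that $v,\bar v$ satisfy the displayed constraints. Let $s_0,s_1,\ldots$ be the random path of honest play from a uniform start. At each node other than the last,
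\[
v_{s_i}\ \ge\ 1-\mathbb E[\bar v_{s_{i+1}}\mid s_i]\ =\ \mathbb E[v_{s_{i+1}}-e_{s_{i+1}}\mid s_i].
\]
At the last node $v\ge1$, and at the first $v_{s_0}\le\frac12+e_{s_0}$. Summing along the path gives
\begin{equation}\label{eq:excess}
\mathbb E\sum_ie_{s_i}\ \ge\ \tfrac12 .
\end{equation}
In (a), every $e_s\ge0$, so~\eqref{eq:excess} gives $\sum_se_s\ge\Pi/2$. The optimum is then at least $Z+\Pi/2$, and we take $\eps=\Pi/(3Z)$. Here $1/\eps=O(Rq^{\ell+7})\le D^{2+\gamma}\polylog S$. In (b), take $\eps=1/(3T)$. An approximate solution would have every $e_s\le\eps$, contradicting~\eqref{eq:excess}.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:lower}}

We first show that the assumed algorithm gives an equivalent circuit of
\begin{equation}\label{eq:speedup}
\text{depth }\ D^{1-\gamma}\polylog S\quad\text{ and size }\ 2^{\polylog S}.
\end{equation}
Take the LP from Lemma~\ref{lem:setcover}, Lemma~\ref{lem:sparse} (a) or Lemma~\ref{lem:sparse} (b), according to the case. It depends on the circuit's input only through the true labels at step $R$. These consist of values of $f_0$, whose bits are parities of input bits. So the LP can be written down in depth $\polylog S$.

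Run the algorithm on it. Since $\log(N/\eps)\le\polylog S$, the work is $2^{\polylog S}$. The time is at most $D^{1-\gamma}\polylog S$; in case (ii) this uses $(2+\gamma)(\frac12-\gamma)\le1-\gamma$. Then read off the output, by comparing the objective value with a threshold in cases (i) and (ii), or by checking the returned vector in case (iii). If the algorithm is randomized, take the majority of $O(S)$ independent runs and fix random bits that are correct for all of the at most $2^S$ inputs. This proves~\eqref{eq:speedup}.

Now apply~\eqref{eq:speedup} $j$ times, where $j$ is a constant with $(1-\gamma)^j<\delta$. Each application keeps the logarithm of the size at $\polylog S$. The final depth is at most $S^{(1-\gamma)^j}\polylog S=O(S^\delta)$. Every language in P has polynomial-size circuits and $\delta$ is arbitrary, so (H) fails. \qed

\section{Appendix}

\subsection{Facility location}

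Each facility $j$ has an opening cost $f_j\ge0$, and each eligible pair $i\sim j$ of a customer and a facility has a cost $c_{ij}\ge0$. The LP minimizes $\sum_jf_jy_j+\sum_{i\sim j}c_{ij}x_{ij}$ subject to $\sum_jx_{ij}\ge1$ and $0\le x_{ij}\le y_j$. It is \emph{$\Delta$-sparse} if each customer and each facility is in at most $\Delta$ pairs. A set-cover LP is the case $f_j=1$, $c_{ij}=0$.

\begin{proof}[Proof of Thm.~\ref{thm:sparse} (ii)]
Let $d_i=\min_{j\sim i}(f_j+c_{ij})$, and call a minimizing $j$ the \emph{best} facility for $i$. Serve any customers with $d_i=0$ for free and remove them. Discard pairs with $c_{ij}>d_i$. Let $F_j=\sum_{i\sim j}d_i$, and discard facilities with $f_j>F_j$ or $F_j=0$. The best facilities of the remaining customers survive. Reassigning customers to them shows that the optimum does not change.

The dual LP maximizes $\sum_i\alpha_i$ subject to $\alpha\ge0$ and $\sum_{i\sim j}(\alpha_i-c_{ij})^+\le f_j$ for all $j$. Every feasible $\alpha$ has $\alpha_i\le d_i$. The choice $\alpha_i=d_i/\Delta$ is feasible, so $\sum_id_i\le\Delta\opt$. For an optimal $\alpha$, use the following constraints and weights.
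\begin{center}
\begin{tabular}{lll}
constraint & optimal multiplier & weight\\ \hline
$x_{ij}\ge0$ & $(c_{ij}-\alpha_i)^+$ & $d_i$\\
$y_j\ge0$ & $f_j-\sum_{i\sim j}(\alpha_i-c_{ij})^+$ & $F_j$\\
$y_j-x_{ij}\ge0$ & $(\alpha_i-c_{ij})^+$ & $d_i$\\
$(\sum_jx_{ij}-1)/\Delta\ge0$ & $\Delta\alpha_i$ & $\Delta d_i$
\end{tabular}
\end{center}
Some optimal solution has all variables in $[0,1]$, so the LP is bounded. Its total weight is $\Omega\le4\Delta\sum_id_i\le4\Delta^2\opt$. Apply Thm.~\ref{thm:lp} with accuracy $\eps/(4\Delta^2)$.

To repair the output, replace $x$ and $y$ by their positive parts, and then lower each $x_{ij}$ to $\min(x_{ij},y_j)$. Finally, serve the deficit of each customer $i$ from its best facility, at cost $d_i$ per unit. None of these steps increases the left side of~\eqref{eq:goal}, and the result is feasible.
\end{proof}

\subsection{Precision}

In Lemma~\ref{lem:agd}, replace the smoothness bound $7$ by a number $\Lambda\in[7,28]$ for which $\Lambda/\mu$ is a perfect square. All arithmetic in Nesterov's method is then rational. Each step maps the last two iterates to the next one by a function that is $O(1)$-Lipschitz in $\|\cdot\|_Q$. So over $k$ steps a rounding error grows by a factor of at most $2^{O(k)}$. The entries of $Q$, and $1/\Omega$, are at most $2^{\operatorname{poly}(N)}/\mu$. It therefore suffices to round each iterate to $\operatorname{poly}(N,1/\eps)$ bits, after aiming for half the error allowed in line~\ref{line:solve}. Arithmetic and matrix inversion on numbers of that length take time $\polylog(N/\eps)$ and polynomial work.

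\end{document}
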